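# Approximating the Permanent in Sublinear Parallel Time via Crossover

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the permanent of every nonnegative $n\times n$ matrix can be approximated, and a perfect matching of every weighted bipartite graph approximately sampled, in $\widetilde O(\sqrt n)$ parallel time with polynomial work. The depth drops to $O(\log^2 n)$ for the monomer–dimer model with polynomially large activities. The same bound therefore holds for perfect matchings in every graph with a polynomial ratio of near-perfect to perfect matchings.

The basic operation is *crossover*: two matchings drawn at slightly different activities exchange their alternating paths and cycles. We prove that one crossover contracts relative entropy by a factor $3/4$ on every weighted graph.

## 1 Introduction

Let $G=(V,E)$ be a graph with positive edge weights $w$, and write $w(M)=\prod_{e\in M}w_e$. The *monomer–dimer distribution* on all matchings and the *perfect matching distribution* are

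$$\mu^{\rm MD}_w(M)=\frac{w(M)}{Z(G)},\qquad \mu^{\rm PM}_w(M)=\frac{w(M)}{\mathrm{pm}(G)}.$$

Here $Z(G)$ is the total weight of all matchings and $\mathrm{pm}(G)$ is the total weight of the perfect ones. If $G$ is bipartite with weight matrix $A$, then $\mathrm{pm}(G)$ is the permanent $\operatorname{per}A$.

### 1.1 Parallel algorithm for the permanent

Mulmuley, Vazirani and Vazirani [MVV87] gave an $\mathsf{RNC}^2$ algorithm for finding a perfect matching. They asked whether a random perfect matching of a bipartite graph can also be generated in $\mathsf{RNC}$, which would yield a parallel approximation of the permanent. Teng [Ten95] found an obstruction to parallelizing the Markov chain approach and conjectured a negative answer. Chen, Liu, Yin and Zhang [CLYZ25] gave $\mathsf{RNC}$ samplers for Ising models and pointed to this question as a major open problem.

Sequentially, Jerrum, Sinclair and Vigoda [JSV04] approximated the permanent in polynomial time, and the best running time is now $\widetilde O(n^3)$ [CGVY26]. These algorithms visit at least $n$ temperatures one after another and run a Markov chain at each. General parallel samplers such as [AGR24] assume a counting oracle. We know of no earlier algorithm with polynomial work and depth $o(n)$.

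**Theorem 1.1 (permanent).** *There is a randomized parallel algorithm that takes $\epsilon\in(0,1/2)$ and a nonnegative rational $n\times n$ matrix $A$ of bit length $L$, and outputs:*

1. *a number that lies in $(1\pm\epsilon)\operatorname{per}A$ with probability at least $3/4$;*
2. *if $\operatorname{per}A>0$, a sample within total variation distance $\epsilon$ of $\mu^{\rm PM}_A$.*

*It runs in $O(\sqrt n\log^3L+\log^2(L/\epsilon))$ parallel time on $(L/\epsilon)^{O(1)}$ processors.*

### 1.2 RNC samplers for matchings at polynomial activity

Jerrum and Sinclair [JS89] showed that the monomer–dimer model can be sampled in time polynomial in the graph size and the weights. At a fixed activity, polylogarithmic depth is known when the maximum degree $\Delta$ is polylogarithmic [HKLYZ26]. For general degrees, Miao and Yin [MY26] obtain depth $\widetilde O(\min\{\Delta,|E|^{1/3},|V|^{1/2}\})$ with near-linear work.

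To reach perfect matchings the activity must be polynomially large, so its effect on the depth is the main issue. We make that effect polylogarithmic.

**Theorem 1.2 (monomer–dimer sampler).** *Let $G$ be any weighted graph and let $W=|V|+\sum_e w_e$. In $O(\log^2(W/\epsilon))$ parallel time on $(W/\epsilon)^{O(1)}$ processors, one can sample from $\mu^{\rm MD}_w$ within total variation distance $\epsilon$, and estimate $Z(G)$ within a factor $1\pm\epsilon$ with probability at least $1-\epsilon$.*

**Corollary 1.3.** *Let $G$ be an unweighted graph on $n$ vertices, not necessarily bipartite, that has a perfect matching. Let $R\ge1$ be a given upper bound on its ratio of near-perfect to perfect matchings. Then its perfect matchings can be sampled and counted with error $\epsilon$ in $O(\log^2(nR/\epsilon))$ parallel time on $(nR/\epsilon)^{O(1)}$ processors.*

Thus the question of [MVV87] has a positive answer whenever the ratio is polynomial, which is the class of graphs treated in [JS89]. This class includes graphs of minimum degree at least $n/2$ [JS89] and periodic lattices [KRS96].

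We also show that sampling is no harder in parallel than crude counting.

**Theorem 1.4 (sampling versus counting).** *For any class of nonnegative rational matrices closed under taking square submatrices, the following are equivalent:*

1. *$\mu^{\rm PM}_A$ can be approximately sampled in $\mathsf{RNC}$;*
2. *$\operatorname{per}A$ can be approximated within $1\pm\epsilon$ in $\mathsf{RNC}$;*
3. *$\operatorname{per}A$ can be approximated within a factor $L^{O(1)}$ in $\mathsf{RNC}$.*

**Remark 1.5.** We do not prove that these statements hold for the class of all matrices, so the general question of [MVV87] remains open. The exponents in our work bounds are large absolute constants.

### 1.3 Technique overview

The union of two matchings consists of alternating paths and cycles. Crossover redistributes all of them between the two matchings at once, in logarithmic depth.

This operation was studied for matchings by Rabinovich, Sinclair and Wigderson [RSW92]. Exchanging clusters between replicas at different temperatures goes back to Swendsen and Wang [SW86]. Cycle exchanges between replicas are also central to OpenAI's sequential FPRAS for perfect matchings in general graphs [Ope26, LM26]. There the analysis is a variance comparison that loses polynomial factors.

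Our main technical result is an entropy inequality that loses only a constant. We reveal an alternating component through a conversation between two players, each holding one matching. Swapping the component exchanges their roles and barely changes the measure. It follows that, for a suitable choice of who speaks first, the matching we discard carries a constant share of the relative entropy. The proof uses the rectangle property of protocols, as in information complexity [BJKS04], and a Bellman function in the sense of [NTV99]. A crossover tree of logarithmic height then gives Theorem 1.2.

For a general matrix, we look for a row and column scaling under which Theorem 1.2 applies. Such scalings play the role of the hole weights of [JSV04] and are also used in [Ope26, CGVY26]. We find one by a two-phase argument modelled on Hopcroft and Karp [HK73]:

- In $\widetilde O(\sqrt n)$ rounds of local rescaling, we reduce the expected number of unmatched vertices to $O(\sqrt n)$.
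- We then restore these vertices one pair at a time.

The second phase needs ratios of permanents that may be exponentially small. An inequality of the type introduced by Simon [Sim80] lets us compute them through shortest paths in logarithmically many rounds.

## 2 Preliminaries

### 2.1 Matchings and holes

A *hole* of a matching is a vertex that it leaves unmatched. A *near-perfect* matching has two holes. We write $M\uplus M'$ for the multiset union of two matchings. Its components are isolated vertices, doubled edges, alternating paths and alternating cycles. To *swap* a component is to exchange its $M$-edges and its $M'$-edges.

When $\mathrm{pm}(G)>0$, the *hole ratios* of $G$ are

$$g(u,v)=\frac{\mathrm{pm}(G-u-v)}{\mathrm{pm}(G)} .$$

By the Heilmann–Lieb theorem [HL72], the polynomial $\sum_M w(M)t^{|M|}$ has only negative real roots. Write them as $-\alpha_i$. If $\mathrm{pm}(G)>0$, then $\sum_i\alpha_i=\sum_{\{u,v\}}g(u,v)$, and therefore

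$$\Pr_{M\sim\mu^{\rm MD}_{\lambda w}}[M\text{ is perfect}]=\prod_i\frac1{1+\alpha_i/\lambda}\ge\frac12\qquad\text{whenever }\lambda\ge2\sum_{\{u,v\}}g(u,v).\tag{1}$$

### 2.2 Relative entropy

We write $\mathrm{KL}(\nu\|\mu)=\sum_x\nu(x)\log\frac{\nu(x)}{\mu(x)}$, with natural logarithms. We use convexity, the chain rule, the data processing inequality, and Pinsker's inequality $d_{\rm TV}^2\le\mathrm{KL}/2$.

### 2.3 Model of computation

We use a CRCW PRAM with unit-cost rational arithmetic, rounding, and coins of rational bias. All numbers that arise have polynomial bit length. Passing to bit operations and fair coins therefore costs a polylogarithmic factor in depth, a polynomial factor in work, and a negligible error.

For tasks with an error parameter, $\mathsf{RNC}$ means depth $\mathrm{polylog}(L/\epsilon)$ and work $\mathrm{poly}(L/\epsilon)$.

## 3 Parallel monomer–dimer sampler via crossover

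Let $\eta>0$ be the absolute constant from Lemma 4.2. Put $\lambda_j=(1+\eta)^{-j}$ and $\mu_j=\mu^{\rm MD}_{\lambda_jw}$. Let $J=O(\log W)$ be the least integer with $\lambda_JW\le1/2$. Our target is $\mu_0$.

> **Algorithm 1: $\mathsf{Crossover}(M,M')$**
>
> 1. For each component $C$ of $M\uplus M'$, compute $k=|M\cap C|-|M'\cap C|\in\{-1,0,1\}$.
> 2. Independently for each $C$, swap it with probability $1/(1+(1+\eta)^k)$.
> 3. Return the first matching of the resulting pair.

> **Algorithm 2: $\mathsf{Sample}(j,\delta)$**
>
> 1. If $\delta\ge W$, return $\varnothing$.
> 2. If $j=J$, draw $\max\{1,\lceil\log_2(1/\delta)\rceil\}$ independent edge sets. Each contains every edge $e$ independently with probability $\lambda_Jw_e/(1+\lambda_Jw_e)$. Return the first set that is a matching, or $\varnothing$ if there is none.
> 3. Otherwise, run $M\gets\mathsf{Sample}(j,7\delta/6)$ and $M'\gets\mathsf{Sample}(j+1,\delta/6)$ independently and in parallel. Return $\mathsf{Crossover}(M,M')$.

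The analysis rests on the following theorem, which is proved in Section 4.

**Theorem 3.1 (entropy contraction).** *Let $M\sim\nu$ and $M'\sim\nu'$ be independent, and let $\widetilde\nu$ be the law of $\mathsf{Crossover}(M,M')$. Then for every $j$,*

$$\mathrm{KL}(\widetilde\nu\|\mu_j)\le\tfrac34\big(\mathrm{KL}(\nu\|\mu_j)+\mathrm{KL}(\nu'\|\mu_{j+1})\big).$$

*Proof of Theorem 1.2.* We run $\mathsf{Sample}(0,\epsilon^2)$.

*Efficiency.* Consider a node of the recursion reached by $a$ calls of the first kind and $b\le J$ calls of the second kind. Its tolerance is $\epsilon^2(7/6)^a6^{-b}$, and it is a leaf once this reaches $W$. The recursion is therefore a fixed binary tree of height $O(\log(W/\epsilon))$ and size $(W/\epsilon)^{O(1)}$. A crossover takes $O(\log|V|)$ time by pointer jumping. A leaf takes $O(\log(W/\epsilon))$ time.

*Accuracy.* We show, by induction from the leaves, that the output of $\mathsf{Sample}(j,\delta)$ has relative entropy at most $\delta$ with respect to $\mu_j$.

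- The point mass at $\varnothing$ has relative entropy $\log(1/\mu_j(\varnothing))\le\lambda_jW\le W$. This handles Step 1.
- In Step 2, each trial is a matching with probability at least $e^{-\lambda_JW}\ge1/2$, and conditioned on this it has law $\mu_J$. The output is thus a mixture of $\mu_J$ and the point mass at $\varnothing$, and the latter has weight at most $\delta$. Convexity gives the claim.
- In Step 3, Theorem 3.1 gives the bound $\frac34(\frac76\delta+\frac16\delta)=\delta$.

Pinsker's inequality now gives the sampling guarantee.

*Counting.* Order the vertices, and let $G_i$ be the subgraph induced by $v_i,v_{i+1},\dots$. The ratio $Z(G_{i+1})/Z(G_i)$ is the probability that $v_i$ is a hole in $G_i$. It is at least $1/W$, because $Z(G_i)\le(1+\sum_ew_e)Z(G_{i+1})$. Estimate all these ratios simultaneously from $(W/\epsilon)^{O(1)}$ samples. Their product is $1/Z(G)$. ∎

The next proposition contains Corollary 1.3.

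**Proposition 3.2.** *Suppose that $\mathrm{pm}(G)>0$ and $\sum_{\{u,v\}}g(u,v)\le R$ for a given $R\ge1$. In $O(\log^2(RW/\epsilon))$ time on $(RW/\epsilon)^{O(1)}$ processors, one can sample from $\mu^{\rm PM}_w$ within distance $\epsilon$. Within the same bounds, and with probability at least $1-\epsilon$, one can estimate $\mathrm{pm}(G)$ with relative error $\epsilon$ and every $g(u,v)$ with additive error $\epsilon$.*

*Proof.* Apply Theorem 1.2 to the weights $\lambda w$ with $\lambda=2R$. By (1), an exact sample is perfect with probability $p\ge1/2$, and it then has law $\mu^{\rm PM}_w$. So we draw $O(\log(1/\epsilon))$ samples and return the first perfect one.

The partition function for $\lambda w$ equals $\lambda^{|V|/2}\,\mathrm{pm}(G)/p$. The hole set equals $\{u,v\}$ with probability $p\,g(u,v)/\lambda$. Estimating the partition function and these probabilities proves the rest. ∎

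## 4 An entropy inequality for crossover

Fix $j$, and write $\mu=\mu_j$, $\mu'=\mu_{j+1}$ and $\pi=\mu\otimes\mu'$. For a law $\rho$ on pairs $(M,M')$ with first marginal $\rho_1$, define

$$\mathcal D(\rho)=\mathbb E_{M\sim\rho_1}\,\mathrm{KL}\big(\rho(\cdot\mid M)\,\|\,\mu'\big)=\mathrm{KL}(\rho\|\pi)-\mathrm{KL}(\rho_1\|\mu).$$

This is the relative entropy lost by discarding $M'$.

**Theorem 4.1.** *If the density $\rho/\pi$ depends only on $M\uplus M'$, then $\mathcal D(\rho)\ge\frac14\mathrm{KL}(\rho\|\pi)$.*

*Proof of Theorem 3.1.* Swapping a component multiplies $\pi(M,M')$ by $(1+\eta)^{-k}$, with $k$ as in Algorithm 1. Hence Algorithm 1 resamples the pair from $\pi$ conditioned on $M\uplus M'$. The law $\rho$ of the new pair therefore satisfies the hypothesis of Theorem 4.1. By data processing, $\mathrm{KL}(\rho\|\pi)\le\mathrm{KL}(\nu\otimes\nu'\|\pi)$. Finally,

$$\mathrm{KL}(\widetilde\nu\|\mu)=\mathrm{KL}(\rho\|\pi)-\mathcal D(\rho)\le\tfrac34\mathrm{KL}(\rho\|\pi).\qquad∎$$

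To prove Theorem 4.1 we need a lemma about trees. Let $p$ be a positive probability distribution on the leaves of a finite rooted tree, and let $f$ be a positive function on the leaves. For a node $t$, let $p(t)$ and $(fp)(t)$ denote the sums over the leaves below $t$. For an internal node $t$, set

$$I_p(t)=\sum_{s\text{ child of }t}(fp)(s)\log\frac{(fp)(s)}{p(s)}\;-\;(fp)(t)\log\frac{(fp)(t)}{p(t)} .$$

This is $(fp)(t)$ times the relative entropy between the laws of the child of $t$ under $fp$ and under $p$.

**Lemma 4.2.** *There is an absolute rational constant $\eta>0$ with the following property. Let $p,q$ be positive distributions on the leaves with $q/p\in[1-\eta,1+\eta]$. For every positive $f$ and every partition of the internal nodes into sets $N_1,N_2$,*

$$\sum_{t\in N_1}I_q(t)+\sum_{t\in N_2}I_p(t)\ \ge\ \frac12\sum_{t}I_p(t).$$

The constant does not depend on the height of the tree, which is why long alternating paths cause no loss. The proof is in Appendix A.

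*Proof of Theorem 4.1.* By continuity we may assume that $\rho/\pi>0$. We use induction on $|V|$. The graph with no vertices is trivial. Fix a vertex $v$.

**The protocol.** Two players hold one matching each. Player 1 announces her partner of $v$. Player 2 announces his partner of that vertex, and they continue alternately. If the walk returns to $v$, they stop. If a player answers "unmatched", they go back to $v$ and walk in the other direction, starting with Player 2, until a player again answers "unmatched".

The possible transcripts form a tree. Let $N_i$ be the set of nodes at which Player $i$ speaks. A leaf records exactly the component of $v$ and the owner of each of its edges.

In version A of the protocol, Player 1 holds $M$. In version B, Player 1 holds $M'$. Let $p$ and $q$ be the laws of the leaf under $\pi$ in versions A and B respectively.

Swapping the component of $v$ is a bijection from the pairs with leaf $\omega$ in version A to the pairs with leaf $\omega$ in version B. It preserves $\rho/\pi$. It multiplies $\pi$ by a factor in $\{1,(1+\eta)^{\pm1}\}$ that depends only on $\omega$. Hence $q/p\in[1-\eta,1+\eta]$, and

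$$f(\omega)=\mathbb E_\pi[\rho/\pi\mid\text{the leaf is }\omega]$$

is the same function in both versions. The laws of the leaf under $\rho$ are $fp$ and $fq$.

The leaves of the two versions induce the same partition of the set of pairs. Let $\rho^P$ and $\pi^P$ be the conditional laws on a part $P$. The chain rule gives

$$\mathrm{KL}(\rho\|\pi)=\sum_tI_p(t)+\sum_P\rho(P)\,\mathrm{KL}(\rho^P\|\pi^P).\tag{2}$$

The law $\pi^P$ is the product of the two monomer–dimer laws on the graph obtained by deleting the component of $v$. The density $\rho^P/\pi^P$ depends only on the union. So the induction hypothesis gives $\mathcal D(\rho^P)\ge\frac14\mathrm{KL}(\rho^P\|\pi^P)$.

**The contribution of $M'$.** Consider version A. For each fixed $M$, expand $\mathrm{KL}(\rho(\cdot\mid M)\|\mu')$ by the chain rule along the protocol, and then average over $M$. The answers of Player 1 are determined by $M$ and contribute nothing. Thus

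$$\mathcal D(\rho)=\sum_{t\in N_2}\rho(t)\,\mathbb E_{M\sim\rho(\cdot\mid t)}\mathrm{KL}\big(\rho(\text{answer}\mid t,M)\,\|\,\pi(\text{answer}\mid t,M)\big)+\sum_P\rho(P)\mathcal D(\rho^P).$$

The event of reaching $t$ is the intersection of a condition on $M$ and a condition on $M'$. Since $\pi$ is a product measure, $\pi(\text{answer}\mid t,M)$ does not depend on $M$. By convexity, the term of node $t$ is at least $I_p(t)$. The same argument applies to version B, so

$$\mathcal D(\rho)-\sum_P\rho(P)\mathcal D(\rho^P)\ \ge\ \max\Big\{\sum_{t\in N_2}I_p(t),\ \sum_{t\in N_1}I_q(t)\Big\}\ \ge\ \frac14\sum_tI_p(t).$$

The last step is Lemma 4.2. Combining this with (2) and the induction hypothesis finishes the proof. ∎

## 5 Parallel permanent algorithm via vertex scaling

Let $G$ be the weighted bipartite graph of $A$, with sides $V_1,V_2$ of size $n$. Below, $H$ is an induced subgraph of $G$ with equal sides, and always $u,a\in V_1$ and $v,b\in V_2$.

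A *scaling* by positive numbers $(s_x)_{x\in V}$ replaces $w_{uv}$ by $s_uw_{uv}s_v$. It preserves $\mu^{\rm PM}$, multiplies $\mathrm{pm}$ by a known factor, and divides $g(u,v)$ by $s_us_v$.

For $K\ge1$, call a weighted graph *$K$-tame* if it has a perfect matching and all its edge weights and hole ratios are at most $K$. Proposition 3.2 applies to a $K$-tame graph with $R=n^2K$. Our goal is to find a tame scaling of $G$.

A *round* consists of polynomially many simultaneous calls to Theorem 1.2 or Proposition 3.2, with all parameters bounded by $L^{O(1)}$, followed by a computation of depth $O(\log^2L)$. A round takes $O(\log^2L)$ time. Each call can be given an arbitrarily small inverse-polynomial failure probability. The lemmas below assume that no estimate fails.

**Lemma 5.1 (balancing).** *Suppose $\mathrm{pm}(H)>0$.*

1. *From estimates of all hole ratios within a factor $\beta$, a $\beta^3$-tame scaling of $H$ can be computed in $O(\log n)$ time.*
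2. *If $H$ is $K$-tame with $K\le n^{O(1)}$, an $8$-tame scaling can be computed in one round. It decreases no hole ratio by more than a factor $2K$.*

**Lemma 5.2 (deleting a pair).** *Let $H$ be $8$-tame, with weights of bit length $L^{O(1)}$, and let $u,v$ be vertices of $H$. In $O(\log L)$ rounds one can decide whether $H-u-v$ has a perfect matching. If it does, one can also find an $8$-tame scaling of $H-u-v$ of bit length $L^{O(1)}$.*

These lemmas are proved in Appendices B and C. Together they let us add a pair of vertices.

**Lemma 5.3 (adding a pair).** *Suppose $\mathrm{pm}(G)>0$ and $H\ne G$. Given an $8$-tame scaling of $H$ of bit length $L^{O(1)}$, one can find in $O(\log L)$ rounds two vertices $x,y\notin H$ and an $8$-tame scaling of the induced subgraph $H+x+y$. The bit length of the new scaling is bounded by a fixed polynomial in $L$.*

*Proof.* We first estimate $\mathrm{pm}(H-T)$, within a constant factor, for every set $T$ of at most four vertices that is split equally between the sides.

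To do so, apply Lemma 5.2 to all pairs in parallel, and then again to all pairs in each resulting graph. Then apply Proposition 3.2 and undo the scalings. If $|T|=4$ and $\mathrm{pm}(H-T)>0$, then Lemma B.1(d) shows that $T$ contains a pair with positive hole ratio. So every nonzero value is found.

Let $x\in V_1$ and $y\in V_2$ lie outside $H$, and put $H^+=H+x+y$. Expanding over the partners of $x$ and $y$ expresses $\mathrm{pm}(H^+)$ and every $\mathrm{pm}(H^+-u-v)$ as a known nonnegative combination of the numbers $\mathrm{pm}(H-T)$. So we know all these quantities within a constant factor.

Some choice of $x,y$ has $\mathrm{pm}(H^+)>0$. Indeed, a perfect matching of $H$ has an augmenting path in $G$, and we can take its endpoints.

For such a choice, round the estimated hole ratios of $H^+$, under the original weights, to powers of two. Then apply both parts of Lemma 5.1. The rounded estimates have bit length bounded in terms of $L$ alone, so bit lengths do not accumulate. ∎

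> **Algorithm 3: Finding a tame scaling**
>
> 1. *Normalization.* If $G$ has no perfect matching, report this. Otherwise scale $G$ so that all weights are at most $1$ and $\mathrm{pm}(G)\ge2^{-n}$.
> 2. *Local rescaling.* Let $\theta=1/(200n)$, and repeat the following.
>    - For every vertex $x$, compute an estimate $\hat h_x$, with additive error $\theta/2$, of the probability $h_x$ that $x$ is a hole under $\mu^{\rm MD}$ with the current weights.
>    - If $\sum_x\hat h_x\le\frac32\sqrt n$, go to Step 3.
>    - Otherwise, double $s_x$ for every $x$ with $\hat h_x\ge\frac32\theta$, and halve $s_x$ for every other $x$.
> 3. *Removing the holes.* Draw a matching from the current $\mu^{\rm MD}$, and let $S$ be its set of holes. Apply Lemma 5.1(2) to $H=G-S$.
> 4. *Restoring the holes.* Apply Lemma 5.3 until $H=G$.

**Lemma 5.4 (local rescaling).** *Throughout Step 2, all weights are at most $4/\theta^2$. The step ends after $O(\sqrt n\log (2n))$ rounds, and then $\sum_xh_x\le2\sqrt n$.*

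The proof is in Appendix D.

**Theorem 5.5.** *If $\operatorname{per}A>0$, then with probability at least $4/5$ Algorithm 3 finds an $8$-tame scaling of $G$ in $O(\sqrt n\log L)$ rounds.*

*Proof.* For Step 1, put $c_{uv}=\lceil\log_2A_{uv}\rceil$ on each edge. These are integers of absolute value $O(L)$. By [MVV87], for such weights one can find a maximum-weight perfect matching, or report that none exists, in $\mathsf{RNC}^2$.

Shortest paths in the residual graph of this matching give integer dual variables $y$ with $y_u+y_v\ge c_{uv}$, and equality holds on the matching. After scaling by $s_x=2^{-y_x}$, all weights are at most $1$ and those of the matching are at least $1/2$.

Step 2 is covered by Lemma 5.4.

For Step 3, let $P(S)$ be the probability that the hole set is $S$. The hole ratio of $(u,v)$ in $G-S$ equals $P(S\cup\{u,v\})/P(S)$. So the expected sum of all hole ratios of $G-S$ is at most $n^2$. Also $\mathbb E|S|\le2\sqrt n$.

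By Markov's inequality, with probability at least $9/10$ we have $|S|\le40\sqrt n$ and all hole ratios of $G-S$ are at most $20n^2$. In that case $G-S$ is $O(n^2)$-tame, and Step 4 takes $O(\sqrt n\log L)$ rounds. All sampling errors and failure probabilities together can be made smaller than $1/10$. ∎

*Proof of Theorem 1.1.* We abort any run of Algorithm 3 that exceeds its resource bounds. The estimate of $\operatorname{per}A$ follows from Theorem 5.5 and Proposition 3.2.

To sample, run $O(\log(1/\epsilon))$ independent copies of Algorithm 3. Discard every scaling under which some weight exceeds $8$. For each remaining scaled weight vector $w$, draw one matching from $\mu^{\rm MD}_{16n^2w}$. Return the first of these that is perfect.

Suppose first that these draws are exact. By Theorem 5.5 and (1), each copy yields a perfect matching with probability at least $2/5$. Conditioned on being perfect, its matching has law $\mu^{\rm PM}_A$, whether or not its scaling is tame. So the total variation error is at most $\epsilon/2$. Implementing the draws by Theorem 1.2 adds at most another $\epsilon/2$. ∎

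*Proof of Theorem 1.4.* Clearly (2) implies (3).

Assume (3). Estimate the permanents of $A$ and of all its $(n-1)\times(n-1)$ submatrices in parallel. Lemma 5.1(1) then gives an $L^{O(1)}$-tame scaling, and Proposition 3.2 gives (1).

Assume (1). The case $\operatorname{per}A=0$ is detected by [MVV87]. Otherwise draw $M=\{e_1,\dots,e_n\}$, where $e_i$ lies in row $i$. Let $p_i$ be the probability of $e_i$ in the submatrix left after deleting the endpoints of $e_1,\dots,e_{i-1}$. Then $\operatorname{per}A=w(M)/\prod_ip_i$.

For an exact sample, a union bound shows that all $p_i\ge1/(100n^2)$ with probability at least $99/100$. We estimate all the $p_i$ simultaneously by sampling, which gives (2). ∎

## References

- [AGR24] N. Anari, R. Gao, A. Rubinstein. Parallel sampling via counting. STOC 2024.
- [BJKS04] Z. Bar-Yossef, T. S. Jayram, R. Kumar, D. Sivakumar. An information statistics approach to data stream and communication complexity. *J. Comput. Syst. Sci.* 68, 2004.
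- [BSVV08] I. Bezáková, D. Štefankovič, V. Vazirani, E. Vigoda. Accelerating simulated annealing for the permanent and combinatorial counting problems. *SIAM J. Comput.* 37, 2008.
- [CGVY26] X. Chen, H. Guo, E. Vigoda, X. Yang. An $\widetilde O(n^3)$-time FPRAS for the permanent. arXiv:2609.20717.
- [CLYZ25] X. Chen, H. Liu, Y. Yin, X. Zhang. Efficient parallel Ising samplers via localization schemes. arXiv preprint, 2025.
- [HK73] J. Hopcroft, R. Karp. An $n^{5/2}$ algorithm for maximum matchings in bipartite graphs. *SIAM J. Comput.* 2, 1973.
- [HKLYZ26] D. Harris, V. Kolmogorov, H. Liu, Y. Yin, Y. Zhang. Near-optimal parallel approximate counting via sampling. arXiv:2604.01263.
- [HL72] O. Heilmann, E. Lieb. Theory of monomer-dimer systems. *Comm. Math. Phys.* 25, 1972.
- [JS89] M. Jerrum, A. Sinclair. Approximating the permanent. *SIAM J. Comput.* 18, 1989.
- [JSV04] M. Jerrum, A. Sinclair, E. Vigoda. A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries. *J. ACM* 51, 2004.
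- [KRS96] C. Kenyon, D. Randall, A. Sinclair. Approximating the number of monomer-dimer coverings of a lattice. *J. Stat. Phys.* 83, 1996.
- [LM26] C. Liu, B. Meng. A simplified proof of the FPRAS for counting perfect matchings. arXiv:2610.26803.
- [MVV87] K. Mulmuley, U. Vazirani, V. Vazirani. Matching is as easy as matrix inversion. STOC 1987.
- [MY26] T. Miao, Y. Yin. Sampling matchings in near-linear time. arXiv:2609.21936.
- [NTV99] F. Nazarov, S. Treil, A. Volberg. The Bellman functions and two-weight inequalities for Haar multipliers. *J. Amer. Math. Soc.* 12, 1999.
- [Ope26] OpenAI. A fully polynomial randomized approximation scheme for perfect matchings in general graphs. Preprint, github.com/openai/math, 2026.
- [RSW92] Y. Rabinovich, A. Sinclair, A. Wigderson. Quadratic dynamical systems. FOCS 1992.
- [Sim80] B. Simon. Correlation inequalities and the decay of correlations in ferromagnets. *Comm. Math. Phys.* 77, 1980.
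- [SW86] R. Swendsen, J.-S. Wang. Replica Monte Carlo simulation of spin-glasses. *Phys. Rev. Lett.* 57, 1986.
- [Ten95] S.-H. Teng. Independent sets versus perfect matchings. *Theoret. Comput. Sci.* 145, 1995.

## Appendix A. A Bellman function (Proof of Lemma 4.2)

Attach to each node $t$ the vector $(a,b,x,y)=(p(t),q(t),(fp)(t),(fq)(t))$. The vector of an internal node is the sum of the vectors of its children. Put $X=y/x$ and $Y=b/a$. All these vectors lie in the convex cone $\mathcal C$ of positive vectors with $X,Y\in[1-\eta,1+\eta]$.

Define three functions on $\mathcal C$, each homogeneous of degree one:

$$\Phi_p=x\log\frac xa,\qquad \Phi_q=y\log\frac yb,\qquad \Psi=x\,(X-Y)^2\,\kappa,\quad\text{where }\kappa=1+25(X-1)^2 .$$

**Claim.** *If $\eta$ is a sufficiently small absolute constant, then $\frac12\Phi_p+\Psi$ and $\Phi_q-\frac12\Phi_p+\Psi$ are convex on $\mathcal C$.*

By homogeneity it suffices to prove convexity on the slice $x=1$. Take any line in this slice, and let primes denote derivatives along it. Then $a$, $b$ and $X$ are affine. Put

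$$\alpha=-a'/a,\qquad \beta=X'-Y',\qquad \gamma=(X-Y)X'.$$

Differentiating $b=aY$ gives $b'/b=Y'/Y-\alpha$ and $Y''=2\alpha Y'=2\alpha(X'-\beta)$. Hence

$$\Phi_p''=\alpha^2,\qquad \Phi_q''=X\Big(\frac{X'}X-\frac{b'}b\Big)^2=X\Big(\alpha+\frac\beta Y-\frac\gamma{XY}\Big)^2,$$

$$\Psi''=2\kappa\beta^2-4\kappa\alpha\gamma+4\kappa(X-Y)\alpha\beta+200(X-1)\beta\gamma+50\gamma^2 .$$

These are quadratic forms in $(\alpha,\beta,\gamma)$ whose coefficients are continuous functions of $(X,Y)$ alone. At $X=Y=1$, the forms for the two functions in the claim are

$$\tfrac12\alpha^2+2\beta^2-4\alpha\gamma+50\gamma^2=\tfrac12(\alpha-4\gamma)^2+2\beta^2+42\gamma^2$$

and

$$(\alpha+\beta-\gamma)^2-\tfrac12\alpha^2+2\beta^2-4\alpha\gamma+50\gamma^2=3\Big(\beta+\frac{\alpha-\gamma}3\Big)^2+\tfrac16(\alpha-16\gamma)^2+8\gamma^2 .$$

Both are positive definite. They remain so for $(X,Y)$ in a neighbourhood of $(1,1)$, which proves the claim.

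For a function $F$ on $\mathcal C$, let $\Delta_tF$ be the sum of its values at the children of $t$ minus its value at $t$. Thus $\Delta_t\Phi_p=I_p(t)$ and $\Delta_t\Phi_q=I_q(t)$. A convex function that is homogeneous of degree one is subadditive, so it has $\Delta_tF\ge0$. The claim therefore gives

$$\min\{I_p(t),I_q(t)\}\ \ge\ \tfrac12I_p(t)-\Delta_t\Psi .$$

At a leaf we have $X=Y$, so $\Psi=0$. Hence $\sum_t\Delta_t\Psi=-\Psi(\text{root})\le0$. Summing the last display over all internal nodes proves the lemma. ∎

## Appendix B. Switching inequalities and balancing (Proof of Lemma 5.1)

Inequalities of the following kind are standard; compare [HL72, JSV04, BSVV08]. Part (c) is the analogue for matchings of Simon's inequality [Sim80].

**Lemma B.1.** *Let $H$ be a weighted bipartite graph, with $u,a\in V_1$ and $v,b\in V_2$. In (b)–(d), assume $\mathrm{pm}(H)>0$.*

- *(a) $Z(H-u)\,Z(H-v)\le Z(H)\,Z(H-u-v)$.*
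- *(b) $g(u,b)\,w_{ab}\,g(a,v)\le g(u,v)$ for every edge $ab$.*
- *(c) If a vertex set $X$ contains $u$ but not $v$, then $g(u,v)\le\sum_{ab}g(u,b)\,w_{ab}\,g(a,v)$. The sum is over the edges with exactly one endpoint in $X$.*
- *(d) If $a\ne u$ and $b\ne v$, then $\mathrm{pm}(H-u-v-a-b)/\mathrm{pm}(H)\le g(u,v)g(a,b)+g(u,b)g(a,v)$.*

*Proof.* (a) Let $M$ miss $u$ and let $M'$ miss $v$. The component of $u$ is a path that enters $V_2$ only along $M'$-edges, so it does not contain $v$. Swapping it gives a pair whose second matching misses both $u$ and $v$. This map is injective and preserves weight.

(d) Let $M$ be perfect, and let $M'$ have hole set $\{u,v,a,b\}$. The path starting at $u$ has odd length, so it ends at $v$ or at $b$. Swapping it is a weight-preserving injection into the pairs counted on the right.

(b) and (c). For a multigraph $U$ of maximum degree two, let $c(U)$ be its number of cycles of length at least four. If the hole sets of $M$ and $M'$ are prescribed, then the number of pairs with $M\uplus M'=U$ is either $0$ or $2^{c(U)}$. This is because the holes determine the owners of the edges on every path.

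Let $\mathcal U$ be the set of multigraphs on the edges of $H$ with degree one at $u$ and $v$ and degree two elsewhere. Since $H$ is bipartite, each consists of an odd $u$–$v$ path, even cycles and doubled edges. Therefore

$$\mathrm{pm}(H)\,\mathrm{pm}(H-u-v)=\sum_{U\in\mathcal U}2^{c(U)}w(U).$$

If $M$ has hole set $\{u,b\}$ and $M'$ has hole set $\{a,v\}$, then $M\uplus M'\uplus\{ab\}\in\mathcal U$. Each $U\in\mathcal U$ arises in this way from at most $2^{c(U-ab)}\le2^{c(U)}$ pairs. This proves (b).

Now suppose that $ab$ lies on the $u$–$v$ path of $U$. Removing it leaves two paths, possibly of length zero. Assign their edges alternately, starting with $M'$ at $u$ and with $M$ at $v$. In either order of $a$ and $b$ along the path, $M$ then misses $u,b$ and $M'$ misses $a,v$. So $U$ arises from exactly $2^{c(U)}$ pairs. Every $u$–$v$ path contains an edge with exactly one endpoint in $X$, and (c) follows. ∎

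*Proof of Lemma 5.1.* Given nonnegative estimates $\hat g$, set

$$s_u=\max_v\hat g(u,v),\qquad s_v=\max_u\frac{\hat g(u,v)}{s_u}\le1 .$$

The matrix $\hat g(u,v)/(s_us_v)$ has all entries at most $1$. It has an entry equal to $1$ in every row and in every column. Let $w'$ and $g'$ be the scaled weights and hole ratios.

(1) All entries of $g'$ are at most $\beta$, and every row and column has an entry that is at least $1/\beta$. For an edge $ab$, choose $u,v$ with $g'(u,b)\ge1/\beta$ and $g'(a,v)\ge1/\beta$. Lemma B.1(b) gives $w'_{ab}\le\beta^3$.

(2) Use Proposition 3.2 to compute $\hat g$ with additive error $1/(16n^2K^3)$. Since $\sum_vw_{uv}g(u,v)=1$, every row of $g$ has an entry that is at least $1/(nK)$. The same holds for every column. Hence

$$s_u\in\Big[\frac1{2nK},\,2K\Big],\qquad s_v\in\Big[\frac1{4nK^2},\,1\Big].$$

After scaling, the additive error is therefore at most $1/2$. So $g'\le3/2$, and every row and column of $g'$ has an entry that is at least $1/2$. As in (1), we get $w'\le6$. Finally, $s_us_v\le2K$. ∎

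## Appendix C. Amplifying a small hole ratio (Proof of Lemma 5.2)

Let $H$ be $8$-tame, and put $\tau=2^{-12}n^{-4}$. In one round we compute a set of *visible* pairs. It contains every pair with $g\ge2\tau$ and only pairs with $g\ge\tau$.

Form a digraph on the vertices of $H$ with the following arcs:

- an arc $a\to b$ of length $0$ for every visible pair $(a,b)$;
- an arc $b\to a$ of length $\lceil\log_2(1/(\tau w_{ab}))\rceil>0$ for every edge $ab$.

Let $d$ be its distance function. It can be computed by repeated min-plus squaring.

**Lemma C.1.** *For all $u\in V_1$ and $v\in V_2$,*

$$\tau\,2^{-d(u,v)}\le g(u,v)\le8\cdot2^{-d(u,v)/4}.$$

*In particular, $g(u,v)=0$ if and only if $d(u,v)=\infty$.*

*Proof.* For the lower bound, take a shortest path $u=a_0\to b_0\to a_1\to\dots\to b_r=v$. Lemma B.1(b) gives $g(u,b_i)\ge g(u,b_{i-1})\,w_{a_ib_{i-1}}\,\tau$. Multiply these inequalities and use $g(u,b_0)\ge\tau$.

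For the upper bound, fix $v$ and $T>0$, and write $d_T=\min\{d,T\}$. Let $u$ attain

$$Q=\max_u\,g(u,v)\,2^{d_T(u,v)/4}.$$

It suffices to show $Q\le8$ and then let $T\to\infty$. This is clear if $(u,v)$ is visible.

Otherwise, let $X$ consist of $u$, all $b$ for which $(u,b)$ is visible, and all $a$ joined to such a $b$ by an edge of weight at least $\tau$. Then $v\notin X$. We claim that every edge $ab$ with exactly one endpoint in $X$ satisfies

$$g(u,b)\,w_{ab}\,2^{d(u,a)/4}\le32\sqrt\tau .\tag{3}$$

There are two cases.

- If $b\in X$ and $a\notin X$, then $w_{ab}<\tau$ and $2^{d(u,a)}\le2/(\tau w_{ab})\le2/w_{ab}^2$. The left side of (3) is at most $8\cdot2^{1/4}\sqrt{w_{ab}}$.
- If $a\in X$ and $b\notin X$, then $g(u,b)<2\tau$ and $2^{d(u,a)}\le2/\tau^2$. The left side of (3) is at most $16\cdot2^{1/4}\sqrt\tau$.

Now combine Lemma B.1(c) with (3) and the inequality $d_T(u,v)\le d(u,a)+d_T(a,v)$. This gives $Q\le32n^2\sqrt\tau\,Q=Q/2$, so $Q=0$. ∎

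*Proof of Lemma 5.2.* If $d(u,v)=\infty$, report that $H-u-v$ has no perfect matching. Otherwise define

$$\phi(x)=\Big\lfloor\tfrac14\min\{d(u,x),d(u,v)\}\Big\rfloor .$$

Scale by $s_a=2^{\phi(a)}$ on $V_1$ and by $s_b=2^{-\phi(b)}$ on $V_2$. The triangle inequality gives $\phi(y)-\phi(x)\le d(x,y)/4+1$ for all $x,y$. By Lemma C.1 and the choice of arc lengths, the new hole ratios and weights satisfy

$$g'(a,b)=g(a,b)\,2^{\phi(b)-\phi(a)}\le16,\qquad w'_{ab}\le2w_{ab}\Big(\frac2{\tau w_{ab}}\Big)^{1/4}\le100n .$$

So the scaled graph is $100n$-tame. The lower bound in Lemma C.1 gives

$$g'(u,v)\ \ge\ \tfrac12\,g(u,v)\,2^{d(u,v)/4}\ \ge\ \frac{g(u,v)^{3/4}}{16n}.$$

Now apply Lemma 5.1(2). The graph is $8$-tame again, and the quantity $t=\log(1/g(u,v))$ has been replaced by a number that is at most $\frac34t+\log(3200n^2)$.

Initially $t\le L^{O(1)}$, by the bound on the bit length. After $O(\log L)$ repetitions we therefore have $g(u,v)=\Omega(n^{-8})$. By Lemma B.1(d), all hole ratios of $H-u-v$ are then at most $128/g(u,v)=O(n^8)$. One more application of Lemma 5.1(2) makes $H-u-v$ $8$-tame.

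In each repetition, $0\le\phi\le\log_2(8/g(u,v))\le L^{O(1)}$ by Lemma C.1. So all scalings have polynomial bit length. ∎

## Appendix D. Analysis of local rescaling (Proof of Lemma 5.4)

Consider one iteration of Step 2 that changes the scaling. Let $D$ be the set of vertices whose scale is doubled. Then $h_x\ge\theta$ on $D$ and $h_x\le2\theta$ outside $D$.

**The weights stay bounded.** The weight of an edge $uv$ increases only if $u,v\in D$. In that case Lemma B.1(a) gives

$$1\ \ge\ \Pr[uv\in M]=w_{uv}\Pr[u\text{ and }v\text{ are holes}]\ \ge\ w_{uv}h_uh_v\ \ge\ w_{uv}\theta^2 .$$

So the new weight is at most $4/\theta^2$.

**A potential function.** From now on, let $w$ denote the weights after Step 1, and let $s$ be the further scaling. Put $z_x=1/s_x$. For an induced subgraph $G'$, define

$$Z_z(G')=\sum_{M}w(M)\prod_{x\text{ a hole of }M\text{ in }G'}z_x .$$

The terms of $Z_z(G)$ are proportional to the current monomer–dimer probabilities. Set

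$$\Gamma=\log\frac{Z_z(G)}{\mathrm{pm}(G)}\ \ge\ 0 .$$

Then $\partial\Gamma/\partial\log z_x=h_x$. Initially $Z_z(G)\le(n+1)^n$ and $\mathrm{pm}(G)\ge2^{-n}$, so $\Gamma\le n\log(2n+2)$.

**The hole probabilities change slowly.** The ratios $r_x(G')=Z_z(G'-x)/Z_z(G')$ satisfy

$$r_x(G')=\frac1{z_x+\sum_{y}w_{xy}\,r_y(G'-x)} ,$$

where $y$ ranges over the neighbours of $x$ in $G'$. Suppose every $z_x$ changes by a factor in $[1/2,2]$. By induction on the size of $G'$, so does every $r_x(G')$. Hence $h_x=z_xr_x(G)$ changes by a factor in $[1/4,4]$.

**Progress.** Let $k=\sum_xh_x$. The estimate of $k$ has error at most $n\theta=1/200$. Thus $k\le2\sqrt n$ when the loop stops, and $k\ge\sqrt n$ whenever it continues.

When it continues, the vertices outside $D$ contribute at most $4n\theta=1/50$ to $k$. Move $\log z$ along a straight line from its old value to its new value. Integrating the gradient shows that $\Gamma$ decreases by at least

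$$\Big(\frac{k-1/50}4-\frac4{50}\Big)\log2\ \ge\ \frac{\sqrt n}8\log 2 .$$

Since $\Gamma\ge0$, there are $O(\sqrt n\log(2n))$ iterations. ∎
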